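\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{exam}{Example}[section]

\title{Kontsevich's theorem and the geometry of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Kontsevich's theorem says that every weight system comes from a Vassiliev invariant. We show that it is false for knots in the 3-torus. More generally, it fails in each degree $n\ge 4$ in every closed oriented aspherical 3-manifold which is not hyperbolic. The obstruction comes from a cycle of twelve four-term relations carried by a torus.

On the other hand, for each $n$, every closed hyperbolic 3-manifold has a finite cover in which the theorem holds up to degree $n$. Thus the validity of the theorem up to degree four in some finite cover characterizes the spherical and the hyperbolic manifolds.

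The theorem also fails for string links in the thickened torus and for long knots in the exterior of any hyperbolic knot.
\end{abstract}

\section{Introduction and main results}

Let $M$ be a connected oriented 3-manifold. We study rational Vassiliev invariants of oriented knots in $M$. An invariant of degree at most $n$ has a \emph{symbol}. This is a function on chord diagrams with $n$ chords, marked by homotopy classes in $M$, and it satisfies the 1-T and 4-T relations. Any function which satisfies these relations is called a \emph{weight system}. A weight system is \emph{integrable} if it is a symbol.

We say that \emph{Kontsevich's theorem holds in $M$ in degree $n$} if every weight system of degree $n$ is integrable. Its validity in all degrees is equivalent to the existence of a universal Vassiliev invariant with values in marked chord diagrams, that is, of a Kontsevich integral for $M$.

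The answer depends on the geometry of $M$. We distinguish three situations.

\subsection{Handlebodies}

The theorem holds in $\mathbb R^3$ by \cite{K} (see also \cite{BN}). It holds in $F^2\times\mathbb R$ for every compact oriented surface $F^2$ with non-empty boundary, and hence in every handlebody \cite{AMR,Li}. We use these results and add nothing to them.

Fiedler \cite[sect.~3]{F} asks whether integration is possible in $F^2\times\mathbb R$ for an arbitrary compact oriented surface, with homological markings of the chords. We take up the same question for general 3-manifolds.

\subsection{Spheres and tori}

Obstructions to integration were studied by Lin \cite{Lin}, Kalfagianni \cite{Ka}, Kirk and Livingston \cite{KiL}, and Vassiliev \cite{V}. They arise from loops in the spaces of possibly singular knots, and they can be non-trivial in reducible manifolds and in certain manifolds with Seifert pieces. In $T^3$, however, every loop of maps of a connected graph is homotopic to a loop of translations, so obstructions of this kind vanish. We find an obstruction which arises from a linear dependence between 4-T relations.

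\begin{theor}\label{tor}
Let $M$ be a compact oriented 3-manifold. Suppose that some finite cover of $M$ contains an embedded, incompressible, non-separating torus. Then Kontsevich's theorem for knots in $M$ fails in every degree $n\ge4$.
\end{theor}

The hypothesis holds for every closed oriented aspherical 3-manifold which is not hyperbolic (Lemma~\ref{cover}). This includes $T^3$, all torus bundles, and all irreducible homology spheres containing an incompressible torus.

The non-integrable weight systems are simple. Smooth all double points of a singular knot according to the orientation, and call the resulting circles its \emph{faces}. Let $a,b,c$ be a basis of $H_1(T^3;\mathbb Z)$. Put $W=1$ on a diagram with four chords if it has three faces, of classes $a$, $2a$ and $b+c$, and put $W=0$ otherwise. Then $W$ is a weight system, and it is not integrable.

In some cases the failure occurs already in degree three.

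\begin{theor}\label{three}
Kontsevich's theorem fails in degree $3$ in each of the following settings:
\begin{enumerate}
\item string links with two strands in $T^2\times[0,1]$;
\item long knots in the exterior of a hyperbolic knot, with both ends on the boundary torus;
\item knots in a closed manifold obtained by gluing the exteriors of two hyperbolic knots along their boundaries.
\end{enumerate}
\end{theor}

Thus the integral of \cite{AMR} has no extension to tangles over the torus. This contrasts with the case of braids on closed surfaces of positive genus, where a universal invariant with values in marked chord diagrams exists \cite{GP}.

\subsection{Hyperbolic manifolds}

The \emph{group} of a singular knot is the image of its fundamental group in $\pi_1M$. It is defined up to conjugation.

\begin{theor}\label{hyp}
Let $M$ be a closed oriented hyperbolic 3-manifold, or let $M=F^2\times\mathbb R$ with $F^2$ closed, oriented and of genus $g\ge2$. A weight system in $M$ is integrable if it vanishes on all diagrams whose group is not free. In particular:
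\begin{enumerate}
\item Kontsevich's theorem holds in $F^2\times\mathbb R$ in all degrees $n\le 2g-2$.
\item For each $n$ there is a number $R_n$ such that Kontsevich's theorem holds up to degree $n$ in every closed oriented hyperbolic 3-manifold of injectivity radius at least $R_n$.
\end{enumerate}
\end{theor}

Together with geometrization, these results give the following characterization.

\begin{theor}\label{main}
For a closed oriented 3-manifold $M$ the following are equivalent:
\begin{enumerate}
\item $M$ is spherical or hyperbolic.
\item For every $n$, Kontsevich's theorem holds up to degree $n$ in some finite cover of $M$.
\item Kontsevich's theorem holds up to degree $4$ in some finite cover of $M$.
\end{enumerate}
If these conditions fail, then $M$ has no Kontsevich integral for knots.
\end{theor}

We do not decide whether the theorem holds in all degrees in a fixed hyperbolic manifold. We also leave open Fiedler's question for knots over the torus, and for knots over a closed surface of genus $g\ge 2$ in degrees greater than $2g-2$.

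The idea behind Theorem~\ref{tor} is the following. A component of a \emph{link} which lies in a torus can be dragged around that torus and through the other components. This is a classical source of relations in skein modules \cite{P}. A knot has no component which could be moved in this way. We show that a cycle of twelve 4-T relations nevertheless drags one \emph{face} of a singular knot around the torus.

\section{Marked chord diagrams and their faces}

By a \emph{curve} we mean an oriented knot, long knot or string link. The ends, if any, are fixed in $\partial M$. A \emph{singular curve} may have finitely many transverse double points. Its \emph{graph} is obtained from the source by identifying the two preimages of each double point. Its \emph{marked diagram} is the chord diagram together with the homotopy class, relative to the ends, of the map from the graph to $M$.

An invariant $v$ is extended to singular curves by the rule $v(C_\times)=v(C_+)-v(C_-)$. It has degree at most $n$ if it vanishes on curves with $n+1$ double points. We use two standard facts (see \cite{Lin,Ka,V}).

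\medskip\noindent
\textbf{Crossing changes.} Suppose that the graphs of two singular curves $C_0$ and $C_1$ are joined by a homotopy. After a $C^0$-small perturbation, the homotopy is an isotopy of singular curves except at finitely many times $t_i$, when one more double point appears. Then
\begin{equation}\label{cross}
v(C_1)-v(C_0)=\sum_i \varepsilon_i\,v(C_{t_i}).
\end{equation}
If one of the two branches is at rest, then $\varepsilon_i=\pm1$ is the sign of its intersection with the surface swept by the other branch, up to a global convention.

\medskip\noindent
\textbf{Triple points.} Suppose that a curve has, besides double points, one triple point with branches $1,2,3$ and independent tangent vectors. Keep the intersection of the branches $1$ and $3$. For $i\in\{1,3\}$, push the branch $2$ so that it meets the branch $i$ just before, or just after, this intersection. Call the resulting singular curves $C_i^-$ and $C_i^+$. Every invariant $v$ satisfies
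\begin{equation}\label{four}
v(C_1^-)-v(C_1^+)+v(C_3^-)-v(C_3^+)=0.
\end{equation}

By (\ref{cross}), the value of an invariant of degree at most $n$ on a curve with $n$ double points depends only on the marked diagram. This function of marked diagrams is the symbol.

\begin{defin}
A \emph{weight system of degree $n$} is a rational function $W$ on marked diagrams with $n$ chords which satisfies the following relations.
\begin{itemize}
\item[(1-T)] $W$ vanishes if some chord has adjacent endpoints and cuts off a null-homotopic loop.
\item[(4-T)] $W$ satisfies (\ref{four}).
\end{itemize}
\end{defin}

The \emph{faces} of a singular curve are the components obtained by smoothing all double points according to the orientation. We record the free homotopy class of each closed face. For each open face we record its ends and its homotopy class relative to them. A new double point between two different faces, at least one of them closed, merges them. A new double point on a single face splits it in two.

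The following is the usual $\mathfrak{gl}(N)$ construction \cite{BN}, with markings.

\begin{lem}\label{faces}
Let $W$ depend only on the collection of faces and, for knots, on the group of the diagram. Suppose that $W$ vanishes whenever a closed face is null-homotopic. Then $W$ is a weight system.
\end{lem}

\begin{proof}
The loop in the 1-T relation is a null-homotopic face.

The four curves in (\ref{four}) have the same group. Indeed, collapsing one short edge of any of their graphs gives the graph of the curve with the triple point. Smoothing the two double points near the triple point connects the incoming branches to the outgoing ones by a cyclic permutation of $1,2,3$. One of the two cyclic permutations occurs for $C_1^-$ and $C_3^+$, and the other occurs for $C_1^+$ and $C_3^-$. The terms of (\ref{four}) therefore cancel in pairs.
\end{proof}

\section{A hexagon of triple points}

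Let $p:\tilde M\to M$ be a covering, possibly the identity. Let $U=T^2\times I$ be embedded in $\tilde M$, and put $A=H_1(U;\mathbb Z)\cong\mathbb Z^2$.

Fix $n\ge3$. Let $C$ be a singular curve in $\tilde M$ with $n-3$ double points, all outside $U$. Suppose that $C\cap U$ consists of an arc $\sigma$ and of $m\ge1$ \emph{vertical arcs} $\{z_j\}\times I$, the vertical arcs all having the same direction.

We shall replace $\sigma$ by singular arcs in $U$ which agree with $\sigma$ near its ends and are homotopic to it relative to the ends. The rest of $C$ stays fixed. All curves and homotopies are put in general position with respect to $p$, and invariants are evaluated on their projections to $M$.

\begin{defin}
Let such an arc have two double points $P$ and $Q$. Let $x\in A$ be the class of the part of the arc between its two visits to $P$. Let $y\in A$ be the corresponding class for $Q$.
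\begin{itemize}
\item The arc has \emph{type $X(x,y)$} if the order of the visits is $P,Q,P,Q$.
\item The arc has \emph{type $N(x,y)$} if the order of the visits is $P,Q,Q,P$.
\end{itemize}
\end{defin}

The group $\pi_1U$ is abelian. Hence the graphs of two arcs of the same type are homotopic in $U$ relative to the ends.

Smoothing an arc of type $X$ gives a single arc, homotopic to $\sigma$. Smoothing an arc of type $N(x,y)$ gives two circles, of classes $y$ and $x-y$, and an arc whose class differs from that of $\sigma$ by $-x$. We call the two circles the \emph{petals}.

For $x,y\in A$, let $\sigma(x,y)$ be an arc with one triple point, whose two consecutive loops at this point have the classes $x$ and $y$. Number the branches in their order along the arc. The curves $C_1^-,C_1^+,C_3^-,C_3^+$ then have the types which appear, in this order, in the expression
\begin{equation}\label{R}
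R(x,y)=X(x,x+y)-N(x+y,x)+N(x+y,y)-X(x+y,y).
\end{equation}

Choose linearly independent elements $a,b\in A$. Let
\[
S=\{\pm a,\ \pm b,\ \pm(a+b)\}
\]
be the corresponding hexagon, with the cyclic order $a,\ a+b,\ b,\ -a,\ -a-b,\ -b$. There are twelve ordered pairs $(x,y)$ with $x,y,x+y\in S$.

\begin{lem}\label{hex}
In the sum of $R(x,y)$ over these twelve pairs, every type which occurs does so exactly twice, with opposite signs. The types which occur are the $X(u,w)$ and $N(u,w)$ with $u$ and $w$ adjacent in $S$.
\end{lem}

\begin{proof}
Two elements $u,w\in S$ are adjacent if and only if $u-w\in S$. So the arguments of each term of (\ref{R}) are adjacent. Conversely, let $u$ and $w$ be adjacent. The type $X(u,w)$ occurs with the sign $+$ in $R(u,w-u)$ and with the sign $-$ in $R(u-w,w)$. The type $N(u,w)$ occurs with the sign $+$ in $R(u-w,w)$ and with the sign $-$ in $R(w,u-w)$. This accounts for all $48$ terms.
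\end{proof}

The cancellation in Lemma~\ref{hex} is a cancellation of types. The two curves of each type are homotopic, but they need not be isotopic. The crossing changes between them produce the obstruction.

\begin{propo}\label{crit}
Let $W$ be a weight system of degree $n$ in $M$. Consider an arc of one of the $24$ types of Lemma~\ref{hex} which moves in $U$, and suppose that the projection of the whole curve to $M$ acquires one new double point. Assume that the value of $W$ on the resulting diagram is as follows:
\begin{itemize}
\item $W=1$ if the type is $N(a+b,a)$ or $N(a+b,b)$, and the new double point comes from an intersection in $\tilde M$ of the petal of class $b$ with a vertical arc;
\item $W=0$ in all other cases.
\end{itemize}
Then $W$ is not integrable.
\end{propo}

\begin{proof}
Suppose that $W$ is the symbol of $v$. Choose an arc $\sigma(x,y)$ for each of the twelve pairs, and add the twelve equations (\ref{four}). All curves in these equations have $n-1$ double points. By Lemma~\ref{hex}, the sum consists of $24$ differences, each between the values of $v$ on two curves of the same type. Join the two curves of each type by a homotopy of the arc in $U$, and apply (\ref{cross}). We obtain
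\begin{equation}\label{total}
0=\sum \pm W(D),
\end{equation}
where $D$ runs over the diagrams of all crossing changes in the $24$ homotopies.

By hypothesis, only the homotopies for the types $N(a+b,b)$ and $N(a+b,a)$ contribute. Each contributes, up to sign, the algebraic intersection number of the vertical arcs with the surface swept by the petal of class $b$. Both homotopies join a resolution of $\sigma(a,b)$ to a resolution of $\sigma(b,a)$. We are free to choose these two arcs and the two homotopies, and we describe them by their projections to $T^2=(A\otimes\mathbb R)/A$.

Choose $P\in T^2$ so that the loops
\[
\lambda_a(t)=P+ta,\qquad \lambda_b(t)=P+tb,\qquad 0\le t\le1,
\]
avoid the points $z_j$. Take $\sigma(a,b)$ and $\sigma(b,a)$ with projections close to $\tau\lambda_a\lambda_b\tau'$ and $\tau\lambda_b\lambda_a\tau'$, with the same paths $\tau$ and $\tau'$.

For the type $N(a+b,b)$, use a generic homotopy whose projection at time $s$ is close to
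\[
\tau\cdot\lambda_a|_{[0,s]}\cdot(\lambda_b+sa)\cdot\lambda_a|_{[s,1]}\cdot\tau'.
\]
The outer double point stays near $P$, and the inner one is near $P+sa$. The petal of class $b$ sweeps a surface whose projection is close to the map
\[
(s,t)\longmapsto P+sa+tb.
\]
The boundary of this surface stays away from the points $z_j$, and the map has degree $\pm d$, where $d=[A:\mathbb Za+\mathbb Zb]$. The $m$ vertical arcs have the same direction. So this homotopy contributes $\pm md$.

For the type $N(a+b,a)$, use the same homotopy with $a$ and $b$ exchanged. Now the petal of class $a$ moves, while the projection of the petal of class $b$ stays close to $\lambda_b$. It never meets a vertical arc, so this homotopy contributes $0$.

Equation (\ref{total}) becomes $0=\pm md$, which is a contradiction.
\end{proof}

\section{Knots in manifolds with essential tori}

We start with the weight system of the introduction.

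\begin{exam}
Let $M=\tilde M=T^3$, and let $U$ be a collar of a torus with basis $a,b$. Let $C$ have one double point and two faces $\ell_0$ and $\ell_1$. The face $\ell_0$ has class $3a+b$, lies in a slightly larger collar, and meets $U$ in the arc $\sigma$. The face $\ell_1$ has class $c$ and meets $U$ in one vertical arc.

Put $W=1$ on the diagrams with four chords whose faces have the classes $a$, $2a$, $b+c$, and $W=0$ on all others. This is a weight system by Lemma~\ref{faces}.

A face of class $b+c$ can only arise when a face of class $b$ in the collar is merged with $\ell_1$. For the types $X$, the only face in the collar has class $3a+b$. For the type $N(u,y)$, the faces in the collar have the classes $y$, $u-y$ and $3a+b-u$. If $W=1$, these must be $a$, $2a$ and $b$ in some order. Since $2a\notin S$, we get $u=a+b$, and the petals have the classes $a$ and $b$. Conversely, merging this petal of class $b$ with $\ell_1$ gives $W=1$. By Proposition~\ref{crit}, $W$ is not integrable.
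\end{exam}

In general, homology classes do not suffice, and we use finite quotients of the fundamental group instead. Recall that the fundamental group of a compact 3-manifold is residually finite \cite{AFW}.

\begin{proof}[Proof of Theorem~\ref{tor}]
The preimage of a non-separating surface in a finite cover has a non-separating component. We may therefore assume that the given cover $p:\tilde M\to M$ is regular.

Put $\pi=\pi_1M$ and $G_1=\pi_1\tilde M$. Let $T\subset\tilde M$ be the torus and let $U$ be a collar of it. We regard $A=\pi_1T$ as a subgroup of $G_1$ and write it additively. A loop in $\tilde M$ is called \emph{odd} if its intersection number with $T$ is odd.

\medskip\noindent
\emph{Step 1: choices.} Make the following choices in turn.
\begin{enumerate}
\item Choose $b\in A\setminus\{0\}$.
\item Choose a normal subgroup $G_2\subset\pi$ of finite index which does not contain $b$ and which lies in the kernel of $G_1\to H_1(G_1;\mathbb Z/2)$. This kernel is itself normal and of finite index in $\pi$. No odd loop belongs to $G_2$.
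\item Choose $a\in A\cap G_2$, linearly independent of $b$. This defines the hexagon $S$.
\item Choose a normal subgroup $G_3\subset\pi$ of finite index, contained in $G_2$, such that the seven elements of $S\cup\{0\}$ are distinct modulo $G_3$.
\item Choose $\eta\in A$ such that $\eta-(a+b)$ is a non-zero element of $G_3$.
\end{enumerate}
Notice that $\eta\equiv b$ modulo $G_2$. Hence $\eta\notin G_2$.

\medskip\noindent
\emph{Step 2: the weight system.} For a diagram $D$ with $n$ chords, put $W(D)=1$ if the following conditions hold, and $W(D)=0$ otherwise:
\begin{itemize}
\item[(i)] the group of $D$ is contained in $G_1$;
\item[(ii)] $D$ has exactly $n-1$ faces, and none of them is null-homotopic;
\item[(iii)] exactly two faces belong to $G_2$, and exactly one of these two belongs to $G_3$.
\end{itemize}
The subgroups $G_i$ are normal, so these conditions are well defined. By Lemma~\ref{faces}, $W$ is a weight system.

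\medskip\noindent
\emph{Step 3: the curve.} As $T$ does not separate, there are loops $\ell_1,\dots,\ell_{n-3}$ in $\tilde M$, each meeting $U$ in a single vertical arc directed upwards. Let $\ell_0$ be a loop of class $\eta$ in a slightly larger collar, meeting $U$ in a single arc $\sigma$. Join each $\ell_j$ to $\ell_{j+1}$ by one double point outside $U$. This gives a singular knot $C$ with $n-3$ double points and with the faces $\ell_0,\dots,\ell_{n-3}$. There are $m=n-3\ge1$ vertical arcs.

Replace $\sigma$ by an arc of one of the $24$ types. The resulting knot has $n-3$ odd faces. Its other faces lie in the collar. For the types $X$ there is one such face, of class $\eta$. For the type $N(u,y)$ there are three, of classes $y$, $u-y$ and $\eta-u$.

\medskip\noindent
\emph{Step 4: the crossing changes.} We verify the hypothesis of Proposition~\ref{crit}. Let $D$ be the diagram obtained when a new double point appears in $M$. There are three cases.

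First, the new double point may fail to be a double point of the curve in $\tilde M$. Then it defines a loop outside $G_1$, and $W(D)=0$ by (i). In the other two cases, (i) holds.

Second, it may be a self-intersection of the moving arc in $U$. Then $D$ has $n-3$ odd faces. Its other faces lie in the collar, and the sum of their classes is $\eta$. If $W(D)=1$, then by (ii) there are exactly two faces in the collar, and by (iii) both belong to $G_2$. This contradicts $\eta\notin G_2$. So $W(D)=0$.

Third, it may be an intersection of the moving arc with a vertical arc. Then a face in the collar is merged with an odd face, and the merged face is odd. For the types $X$ we get $n-3$ faces, so $W(D)=0$. For the type $N(u,y)$ we get $n-3$ odd faces and two of the three faces $y$, $u-y$, $\eta-u$.

Suppose that $W(D)=1$. The classes $y$ and $u-y$ lie in $S$, so they do not belong to $G_3$. By (iii), the face $\eta-u$ survives and belongs to $G_3$. The choice of $G_3$ forces $u=a+b$, and then the petals have the classes $a$ and $b$. The surviving petal belongs to $G_2$, so it has class $a$. Hence the merged petal has class $b$.

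Conversely, suppose that $u=a+b$ and that the petal of class $b$ is merged. The two surviving faces in the collar are $a\in G_2\setminus G_3$ and $\eta-a-b\in G_3\setminus\{0\}$. Thus (i)--(iii) hold and $W(D)=1$.

By Proposition~\ref{crit}, $W$ is not integrable.
\end{proof}

The next lemma is standard. It shows that Theorem~\ref{tor} applies to all closed oriented aspherical manifolds which are not hyperbolic.

\begin{lem}\label{cover}
Let $M$ be a closed oriented 3-manifold which is neither spherical nor hyperbolic. Then a finite cover of $M$ contains an embedded non-separating sphere, or an embedded non-separating incompressible torus. If $M$ is aspherical, it is a torus.
\end{lem}

\begin{proof}
By geometrization \cite{AFW}, one of the following holds: $M$ contains an essential embedded sphere; $M$ is irreducible and contains an embedded incompressible torus; or $M$ is an aspherical Seifert manifold. The first case does not occur when $M$ is aspherical.

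In the last case, a finite cover of $M$ is a circle bundle over an oriented surface of positive genus. Take the torus lying over a non-separating simple closed curve.

In the first two cases, let $\Sigma$ be the sphere or the torus. We may suppose that it separates. Then $\pi_1M=\pi'*_B\pi''$, where $B=\pi_1\Sigma$ is a proper subgroup of both factors. The subgroup $B$ is an intersection of subgroups of finite index. For the sphere this is residual finiteness, and for the torus it is Hamilton's theorem on abelian subgroups of Haken manifold groups \cite{Ha}. So there is a finite quotient of $\pi_1M$ in which the image of $B$ is a proper subgroup of the images of both $\pi'$ and $\pi''$.

In the corresponding cover, every vertex of the finite graph dual to the preimage of $\Sigma$ has valence at least two. This graph contains a cycle, and an edge of the cycle gives a non-separating component.
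\end{proof}

For spheres the obstruction is the familiar one in degree one (compare \cite{KiL,V}). We include the argument in the form needed for Theorem~\ref{main}.

\begin{lem}\label{sphere}
If a finite cover of $M$ contains an embedded non-separating sphere, then Kontsevich's theorem fails in $M$ in degree $1$.
\end{lem}

\begin{proof}
Take the cover $\tilde M$ to be regular. For a diagram with one chord, put $W=1$ if its group lies in $\pi_1\tilde M$ and neither face is null-homotopic. Put $W=0$ otherwise. This is a weight system by Lemma~\ref{faces}.

Choose a knot in $\tilde M$ which meets a collar $S^2\times I$ of the sphere in two vertical arcs with the same direction. Move the first arc, relative to its ends, through a closed loop of arcs whose trace generates $\pi_2(S^2\times I)$. Project this motion to $M$.

Crossing changes which do not lift to $\tilde M$ have $W=0$. Self-crossings of the moving arc have a null-homotopic face, so they also have $W=0$. At a crossing with the second arc, each face has intersection number $\pm1$ with the sphere, so $W=1$. The algebraic number of these last crossings is $\pm1$. If $W$ were a symbol, then (\ref{cross}) would give $0=\pm1$.
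\end{proof}

\section{Failure in degree three}

We prove Theorem~\ref{three} by applying Proposition~\ref{crit} with $n=3$, $\tilde M=M$ and $m=1$. In each case $a,b$ is a basis of $A$, and $W$ is a weight system by Lemma~\ref{faces}.

We use the standard fact that the peripheral subgroup $A$ of a hyperbolic knot group is malnormal: if $g\notin A$, then $gAg^{-1}\cap A$ is trivial. In particular, an element $xgy$ with $x,y\in A$ determines $x$ and $y$. In products we write $A$ multiplicatively.

\medskip\noindent
\textbf{1. String links in $T^2\times[0,1]$.} Let $U$ be the whole manifold and let $C$ be the trivial string link. The first strand is $\sigma$, and the second strand is the vertical arc. Put $W=1$ if there are exactly three faces, namely:
\begin{itemize}
\item an arc of class $-a-b$ joining the ends of the first strand;
\item an arc of class $b$ joining the ends of the second strand;
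\item a circle of class $a$.
\end{itemize}
The classes of the arcs are measured relative to the vertical strands. Put $W=0$ otherwise.

A self-intersection of the moving arc leaves the second strand with class $0$, so $W=0$. An intersection of the open face of the moving arc with the second strand exchanges the upper ends, so again $W=0$. Finally, suppose that a petal of class $z$ in an arc of type $N(u,y)$ meets the second strand. The three faces then have the classes $-u$, $z$ and $u-z$. Hence $W=1$ exactly when $u=a+b$ and $z=b$. Proposition~\ref{crit} applies.

\medskip\noindent
\textbf{2. Long knots.} Let $U$ be a collar of the boundary torus. Identify the two ends by a path in this torus, so that arcs have classes in $\pi_1M$. Let $C$ be a long knot of class $g\notin A$ which meets $U$ in its initial arc $\sigma$ and in a final vertical arc. Put $W=1$ if there are exactly two faces, the open face has class $(ab)^{-1}gb$, and the closed face is not null-homotopic. Put $W=0$ otherwise.

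After a self-intersection of the moving arc, the open face has a class $xg$ with $x\in A$. By malnormality, $W=0$. If the open face meets the vertical arc, then the new open face lies in $U$. Its class belongs to $A$, so $W=0$. If a petal of class $z$ in an arc of type $N(u,y)$ meets the vertical arc, then the open face has class $u^{-1}gz$, and the other petal is the only closed face. By malnormality, $W=1$ exactly when $u=ab$ and $z=b$. Proposition~\ref{crit} applies.

\medskip\noindent
\textbf{3. Two exteriors glued together.} Write $\pi_1M=\pi'*_A\pi''$, and let $U$ be a collar of the common torus. Choose $g'\in\pi'\setminus A$ and $g''\in\pi''\setminus A$.

For $x,y\in A$, the conjugacy class of $xg'yg''$ determines $x$ and $y$. Indeed, suppose that $xg'yg''$ is conjugate to $x_1g'y_1g''$. By the conjugacy theorem for amalgamated products, there are $h,k\in A$ with
\[
x_1g'y_1=h\,xg'y\,k^{-1},\qquad g''=k\,g''\,h^{-1}.
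\]
Malnormality in $\pi''$ gives $h=k=1$. Malnormality in $\pi'$ then gives $x_1=x$ and $y_1=y$. Moreover, $xg'yg''$ is not conjugate into either factor.

Let $C$ consist of an arc $\sigma$ crossing $U$, an arc representing $g'$, a vertical arc crossing $U$ back, and an arc representing $g''$. Put $W=1$ if there are exactly two faces, one conjugate to $(ab)^{-1}g'bg''$ and the other not null-homotopic. Put $W=0$ otherwise.

After a self-intersection of the moving arc, one face has a class $xg'g''$ and all other faces lie in $U$. So $W=0$. If the face which is not a petal meets the vertical arc, then every new face is conjugate into a factor, and $W=0$. If a petal of class $z$ in an arc of type $N(u,y)$ meets the vertical arc, the faces are $u^{-1}g'zg''$ and the other petal. Hence $W=1$ exactly when $u=ab$ and $z=b$. Proposition~\ref{crit} applies, and Theorem~\ref{three} is proved. \qed

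\section{Integration in hyperbolic manifolds}

We use the following known results.

\begin{itemize}
\item[(A)] Every weight system for knots in a handlebody is integrable \cite{K,AMR,Li}.
\item[(B)] Let $M=\mathbb H^3/\pi$ be closed, or let it be the Fuchsian manifold $F^2\times\mathbb R$ with $F^2$ closed. Then every non-trivial finitely generated free subgroup $H\subset\pi$ is convex cocompact, and $M_H=\mathbb H^3/H$ is an open handlebody. In the closed case this follows from the tameness and covering theorems, since a free group is not a virtual fibre group (see \cite{AFW}).
\item[(C)] For each $k$ there is a constant $c_k$ with the following property. A group of isometries of $\mathbb H^3$ generated by at most $k$ elements is either free, or contains a non-trivial element which moves some point by less than $c_k$ \cite{KW}.
\end{itemize}

The use of coverings to construct Vassiliev invariants is taken from \cite{Li}. Here the covering is adapted to the group of the diagram.

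For a subgroup $H$, let $W_H$ be the function which equals $W$ on the diagrams whose group is conjugate to $H$, and which vanishes on all other diagrams. The terms of a 4-T relation have the same group. So if $W$ is a weight system, then $W_H$ is one too.

\begin{lem}\label{lift}
Let $M$ be as in Theorem~\ref{hyp}, and let $W$ be a weight system of degree $n\ge1$. If $H$ is finitely generated and free, then $W_H$ is integrable.
\end{lem}

\begin{proof}
An invariant $u$ of knots in $\mathbb R^3$ defines an invariant $\bar u$ of knots in any oriented quotient of $\mathbb H^3$. If $K$ is null-homotopic, let $\bar u(K)$ be the value of $u$ on a lift of $K$. Otherwise put $\bar u(K)=0$. The degree of $\bar u$ is at most that of $u$, and its symbol is supported on the diagrams with trivial group. Together with Kontsevich's theorem in $\mathbb R^3$, this proves the lemma for $H=1$.

Now let $H\ne1$, and let $p:M_H\to M$ be the covering. The group of deck transformations of $p$ acts properly discontinuously on the compact convex core of $M_H$. Its order $e$ is therefore finite.

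Define a weight system on $M_H$ by
\[
\tilde W(\tilde D)=
\begin{cases}
W(p\tilde D)/e &\text{if the group of $\tilde D$ is all of $H$,}\\
0&\text{otherwise.}
\end{cases}
\]
By (A) and (B), it is the symbol of an invariant $\tilde v$. The restriction of $\tilde v$ to knots in a ball is an invariant $u$ of degree at most $n-1$, because $H\neq1$. Subtracting $\bar u$, we may assume that $\tilde v$ vanishes on all knots contained in balls.

For a knot $K:S^1\to M$, put
\[
v(K)=\sum_{\tilde K}\tilde v(\tilde K),
\]
where $\tilde K:S^1\to M_H$ runs over all lifts of $K$.

This sum is finite. Let $L$ be the length of $K$. Since $H$ is convex cocompact, the points of $M_H$ with injectivity radius at most $L$ form a compact set. This set contains only finitely many preimages of the base point of $K$. A lift which starts outside it is contained in an embedded ball, and so contributes zero. Isotopies lift, hence $v$ is an isotopy invariant.

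Let $K$ be singular, and let $\tilde K$ be a lift of the map $K:S^1\to M$. If a double point of $K$ is not a double point of $\tilde K$, then its two resolutions have isotopic lifts. In this case $\tilde K$ contributes zero to $v(K)$. So $v(K)$ is the sum of $\tilde v$ over the lifts of the \emph{graph} of $K$.

It follows that $v$ has degree at most $n$, and that its symbol on a diagram $D$ is the sum of $\tilde W$ over the lifts of $D$. A lift with group $H$ exists only if the group of $D$ is conjugate to $H$. In that case there are exactly $e$ such lifts. The symbol of $v$ is therefore $W_H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyp}]
Degree zero is trivial, so let $n\ge1$. In the rational vector space generated by knots, let $\mathcal F_n$ be the span of the singular knots with $n$ double points. Let $\mathcal A_n$ be the space of marked diagrams with $n$ chords, modulo the 1-T and 4-T relations. There is a natural surjection
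\[
\mathcal A_n\longrightarrow\mathcal F_n/\mathcal F_{n+1},
\]
and a weight system is integrable if and only if it vanishes on the kernel.

Let $Z$ belong to this kernel. It is a finite combination of diagrams. Since $W$ vanishes on diagrams whose group is not free, $W(Z)$ is a finite sum of terms $W_H(Z)$ with $H$ finitely generated and free. Each term vanishes by Lemma~\ref{lift}. Hence $W$ is integrable.

The graph of a knot with $n$ double points has fundamental group of rank $n+1$. In the fundamental group of a closed surface of genus $g$, a subgroup generated by fewer than $2g$ elements has infinite index, and is therefore free. This proves statement 1. By (C), statement 2 holds with $R_n=c_{n+1}$.
\end{proof}

\section{The characterization}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that condition 1 holds. If $M$ is spherical, take the cover $S^3$. If $M$ is hyperbolic, it has only finitely many closed geodesics of length less than $2R_n$, counting iterates. By residual finiteness, some normal subgroup of finite index avoids their conjugacy classes. The corresponding cover has injectivity radius at least $R_n$, and Theorem~\ref{hyp} gives condition 2.

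Condition 2 clearly implies condition 3.

Finally, suppose that $M$ is neither spherical nor hyperbolic. By Lemma~\ref{cover}, a finite cover of $M$ contains a non-separating sphere or a non-separating incompressible torus. Passing to a common cover, we see that every finite cover $M'$ of $M$ has the same property. By Lemma~\ref{sphere} or Theorem~\ref{tor}, Kontsevich's theorem fails in $M'$ in degree $1$ or in degree $4$. So condition 3 fails. Taking $M'=M$ gives the last assertion.
\end{proof}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item The weight systems in Theorems~\ref{tor} and~\ref{three} take only the values $0$ and $1$, and the obstruction is a non-zero integer. So no non-zero multiple of them can be integrated over any field of characteristic zero.
\item The hexagon argument gives no obstruction for knots in $T^2\times\mathbb R$, because a knot can be kept away from a horizontal torus. The second strand in Theorem~\ref{three} supplies the missing vertical arc.
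\item Weight systems defined by faces underlie the HOMFLY power series of Kalfagianni and Lin in rational homology spheres \cite{KaL}. Theorem~\ref{hyp} concerns arbitrary weight systems, but it restricts the groups of the diagrams.
\end{enumerate}

\noindent\textbf{Question.} Does Kontsevich's theorem hold in all degrees for knots in every closed hyperbolic 3-manifold, and in every thickened closed surface? In the hyperbolic cases, Theorem~\ref{hyp} reduces this question to weight systems supported on diagrams whose group is not free.

\end{document}
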